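# A standard zero-free region without exceptional zeros for GL(3)×GL(3) Rankin–Selberg L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every GL(3)×GL(3) Rankin–Selberg $L$-function over a fixed number field has a zero-free region of de la Vallée Poussin type, uniform in both representations and with no exceptional zero. In particular $L(1,\pi,\mathrm{Ad})\gg1/\log C(\pi)$ for every cusp form $\pi$ on GL(3). This is the GL(3) analogue of the theorem of Goldfeld, Hoffstein and Lieman. Neither self-duality nor the Ramanujan conjecture is assumed.

## 1. Introduction

Fix a number field $F$. Cuspidal representations are unitary, $C(\pi)\ge3$ is the analytic conductor, and $L$-functions have no gamma factors.

**Theorem 1.** *There is $c_F>0$ such that, for all cuspidal representations $\pi,\pi'$ of $\mathrm{GL}_3(\mathbb A_F)$,*
$$L(s,\pi\times\pi')\ne0\qquad\text{for}\qquad \Re s\ge1-\frac{c_F}{\log\big(C(\pi)C(\pi')(|\Im s|+3)\big)}.$$

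Put $L(s,\pi,\mathrm{Ad})=L(s,\pi\times\tilde\pi)/\zeta_F(s)$.

**Corollary 2.** *For $\pi,\pi'$ as above:*

1. $L(1,\pi,\mathrm{Ad})\gg_F1/\log C(\pi)$.
2. *If $L(s,\pi\times\pi')$ is entire and $t\in\mathbb R$, then $|L(1+it,\pi\times\pi')|\gg_{\pi,\pi'}1/\log(|t|+3)$ and*
$$\big|\log|L(1+it,\pi\times\pi')|\big|\ll_F\log^{4/5}\big(C(\pi)C(\pi')(|t|+3)\big).$$

### Previous results

Write $Q=C(\pi)C(\pi')(|\Im s|+3)$. For a general pair, the best known results were the following. They hold in every rank.

- Brumley [Br] proved a zero-free region of width $Q^{-A}$, and polynomial lower bounds for values and residues on $\Re s=1$.
- Harcos and Thorner [HT] proved that a region of width $c_\varepsilon Q^{-\varepsilon}$ contains at most one zero.
- Thorner [Th] proved a zero-free region of width $cQ^{-\varepsilon}$ when $\pi'$ is fixed, with $c=c(\pi',\varepsilon)$ ineffective.

Logarithmic width was known only under extra symmetry. It holds, apart from a possible exceptional zero, under self-duality hypotheses and when $\pi'$ is a twist of $\tilde\pi$ [HuT, HT]. On GL(3)×GL(3), exceptional zeros were eliminated, up to abelian factors, when one representation is a twist of a symmetric square lift [RW1, TZ] and in certain cases with a self-twist [TZ].

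For non-self-dual Maass forms on $\mathrm{SL}_3(\mathbb Z)$, Theorem 1 is therefore new even for a fixed general pair as $|\Im s|\to\infty$. Corollary 2(1) is also new. Its GL(2) prototype is in [HL].

### Method

We use the mechanism of Benli, Goel, Twiss and Zaman [BGTZ, §5], who follow Graham. An exceptional zero forces a nonnegative sequence, for them $1*\chi_1$, to be sparse. They weight it by a square and obtain two competing estimates for a twisted sum that it dominates. One estimate comes from sparsity and the other from analytic continuation.

Here the twist is a cubic expression in the Hecke eigenvalues. Let $a,b$ be the Satake traces of $\pi,\pi'$, and let $\omega,\omega'$ be the central characters.

- An exceptional zero of $L(s,\pi\times\tilde\pi)$ makes $|a|^2$ sparse.
- An exceptional zero of an entire $L(s,\pi\times\tilde\pi')$ makes $|a+b|^2$ sparse. A square weight then sifts out the primes where $\omega$ is far from $\omega'$. At the remaining primes, $a^3\bar\omega\approx-b^3\bar\omega'$.

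The competing estimate for $\Re(a^3\bar\omega)$ comes from the exterior and symmetric squares of the adjoint lift to GL(8). The two estimates contradict each other, so the zero cannot exist.

We average over primes, which makes Selberg's weights unnecessary. The use of symmetric square $L$-functions goes back to [HL, HR, Ba1]. The smallness of $|a+b|^2$ is also exploited in [Th].

### Inputs

**Proposition 3.** *There is a finite set $S_F$ of places with the following property. For every cuspidal $\pi$ on $\mathrm{GL}_3(\mathbb A_F)$ there is an isobaric automorphic representation $\Pi$ of $\mathrm{GL}_8(\mathbb A_F)$ such that, whenever $v\notin S_F$ and $\pi_v$ is unramified with Satake parameter $A_v$, the component $\Pi_v$ is unramified with parameter $\mathrm{Ad}\,A_v$.*

The construction by triality is due to Gan [Ga]. He proves the weak lift when $\pi$ has a discrete series component at a finite place, and he sketches the general case. We need every $\pi$, and we need control of the exceptional places. Section 7 therefore deduces Proposition 3 from the stable twisted trace formula [MW] and Arthur's classification [Ar]. The last hypotheses of those two works are removed in the recent preprints [AGIKMS, HD], so our results rely on these preprints too.

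We also use the recent theorem that $(1-\beta)\log q\gg1$ for real zeros $\beta$ of real primitive Dirichlet $L$-functions of conductor $q$ [OA, Ba2].

## 2. Averages over primes

### Conventions

Let $\mathcal L\ge1$. We work over a number field $K$ with a finite set $S$ of places. The set $S$ contains the archimedean places and those dividing $2D_K$, and
$$[K:\mathbb Q]\ll1,\qquad \log D_K+\sum_{\mathfrak p\in S}\log N\mathfrak p\ll\mathcal L .$$
A cuspidal $\sigma$ on $\mathrm{GL}_n(\mathbb A_K)$, with $n\le8$, is *controlled* if it is unramified outside $S$ and $\log C(\sigma)\ll\mathcal L$. We start with $K=F$ and make boundedly many constructions, so all implied constants depend only on $F$.

Write $\sigma=\sigma^*\otimes|\cdot|^{it_\sigma}$, where the central character of $\sigma^*$ is trivial on the diagonal positive reals. For standard facts on Rankin–Selberg $L$-functions see [HT, §2].

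A character $\eta$ of bounded order that is unramified outside $S$ has bounded conductor exponents, so it is controlled. We call the corresponding cyclic extension $E/K$ *small*. The conventions above hold for $E$ and the places above $S$. Base change [AC] takes controlled representations to isobaric sums of controlled representations. Moreover
$$L^S(s,\sigma_E\times\sigma'_E)=\prod_jL^S(s,\sigma\times\sigma'\otimes\eta^j),$$
so zeros in $0<\Re s<1$ persist under base change. A cuspidal representation of $\mathrm{GL}_3$ either stays cuspidal or becomes a sum of three characters. It stays cuspidal if $E/K$ is quadratic.

**Lemma 4.** *There is $c\gg1$ with the following property. If $\sigma$ is controlled on $\mathrm{GL}_n$ and $L(\rho,\sigma)=0$ with $|\rho-1|\le c/\mathcal L$, then $n\ge4$, $\sigma^*$ is self-dual, and $L(\Re\rho,\sigma^*)=0$.*

*Proof.* The number $\Re\rho$ is a real zero of the $L$-function of $\sigma\otimes|\cdot|^{i\Im\rho}$. Standard $L$-functions have no exceptional zero if they are not self-dual, or if $n\in\{2,3\}$ ([HR, Ba1]; see [TZ, Proposition 1.1]).

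In the self-dual case with $n=1$, we get a zero of the Dedekind zeta function of a field of bounded degree and discriminant $e^{O(\mathcal L)}$. For small $c$, Stark [St, Lemma 8] shows that it is a zero of the zeta function of a quadratic subfield. This contradicts [OA]. ∎

### The averaging operator

For a function $f$ of pairs $(\mathfrak p,k)$ with $\mathfrak p\notin S$ and $k\ge1$, put
$$\mathbb E_\delta f=\delta\sum_{\mathfrak p,k}\frac{f(\mathfrak p,k)\log N\mathfrak p}{N\mathfrak p^{k(1+\delta)}},\qquad \langle f\rangle=\lim_{\delta\to0^+}\mathbb E_\delta f .$$
Let $A_\sigma(\mathfrak p)$ be the Satake parameter. Let $\lambda_\sigma$, $V_\sigma$ and $W_\sigma$ be the traces of $A_\sigma(\mathfrak p)^k$ in the standard representation, its symmetric square and its exterior square. Thus $\lambda_\sigma^2=V_\sigma+W_\sigma$. All three are real if $\sigma$ is self-dual. For a character we write $\chi$ for $\lambda_\chi$.

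By the theorems of Jacquet–Shalika and Shahidi, $\langle\lambda_\sigma\bar\lambda_{\sigma'}\rangle$ is $1$ if the cuspidal representations $\sigma,\sigma'$ are isomorphic, and $0$ otherwise.

We use three kinds of pairs $(Z,f)$, with $\sigma,\sigma',\chi$ controlled. In the last two, $\sigma$ is self-dual on $\mathrm{GL}_n$.

| $Z(s)$ | $f$ | Pole on $\Re s=1$ |
|---|---|---|
| $L^S(s,\sigma\times\sigma')$ | $\lambda_\sigma\lambda_{\sigma'}$ | exactly when $\sigma'^*\cong\tilde\sigma^*$, at $1-it_\sigma-it_{\sigma'}$ |
| $L^S(s,\sigma,\mathrm{Sym}^2\otimes\chi)$ | $V_\sigma\chi$ | only if $(\chi^*)^n=1$, at $1-it_\chi$ |
| $L^S(s,\sigma,\wedge^2)$ | $W_\sigma$ | only if $n$ is even, at $1$ |

Each $Z$ is holomorphic on $\mathbb C$ except for at most one simple pole on each of the lines $\Re s=0$ and $\Re s=1$. For the last two rows see [Tak, Theorem 7.1] and [Be, K1].

Each $Z$ has finite order [GL] and a functional equation [Sh]. Its local factors are those given by the local Langlands correspondence, up to roots of unity in the $\varepsilon$-factors [He]. In particular its analytic conductor is $e^{O(\mathcal L)}$.

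Put $p_\delta(Z)=\delta^2/(\delta^2+\gamma^2)$ if $Z$ has a pole at $1+i\gamma$, and $p_\delta(Z)=0$ if it has no pole on that line.

**Lemma 5.** *Let $(Z,f)$ be as above. Assume that $\mathbb E_\delta|f|<\infty$ for all $\delta>0$, which is automatic in the first row. Let $0<\delta\le1/\mathcal L$.*

*(a) We have $\Re\,\mathbb E_\delta f\le p_\delta(Z)+O(\delta\mathcal L)$. If $Z(\beta)=0$ with $0<\beta<1$, then $\delta/(1+\delta-\beta)$ may be subtracted from the right side.*

*(b) In the first row, if $Z$ has no zero in $|s-1|\le c/\mathcal L$, then $\Re\,\mathbb E_\delta f=p_\delta(Z)+O_c(\delta\mathcal L)$.*

*Proof.* Multiply $Z$ by linear factors that remove its poles, obtaining an entire function $Z_0$. The functional equation and Phragmén–Lindelöf give $|Z_0(s)|\le e^{O(\mathcal L)}$ for $|s-3|\le20$. The Euler product gives $|Z_0(3)|\gg1$. Landau's lemma now gives
$$\frac{Z_0'}{Z_0}(s)=\sum_{|\rho-3|\le10}\frac1{s-\rho}+O(\mathcal L)\qquad(|s-3|\le5),$$
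where $\rho$ runs over the zeros. Since $\mathbb E_\delta f=-\delta(Z'/Z)(1+\delta)$, we obtain
$$\Re\,\mathbb E_\delta f=p_\delta(Z)-\sum_{|\rho-3|\le10}\Re\frac{\delta}{1+\delta-\rho}+O(\delta\mathcal L).\tag{1}$$
Absolute convergence implies $\Re\rho\le1$, so every term of the sum is nonnegative. This proves (a).

For (b), let $\delta_0=1/\mathcal L$. From $2|f|\le|\lambda_\sigma|^2+|\lambda_{\sigma'}|^2$ and (a) we get $\mathbb E_{\delta_0}|f|\ll1$. Hence (1) gives $\sum_\rho\Re(1+\delta_0-\rho)^{-1}\ll\mathcal L$. By hypothesis,
$$|1+\delta-\rho|\ge|1-\rho|\gg_c|1+\delta_0-\rho|.$$
Therefore $\Re(1+\delta-\rho)^{-1}\ll_c\Re(1+\delta_0-\rho)^{-1}$, and (1) gives (b). ∎

## 3. Properties of the adjoint lift

Let $\pi$ be controlled on $\mathrm{GL}_3$. Suppose that it has a *lift*: an isobaric $\Pi=\boxplus_i\Pi_i$, unramified outside $S$, with $A_\Pi(\mathfrak p)=\mathrm{Ad}\,A_\pi(\mathfrak p)$ for all $\mathfrak p\notin S$. The lift is self-dual, and its base change to a small extension is again a lift. We abbreviate $\lambda_{\Pi_i},V_{\Pi_i},W_{\Pi_i}$ to $\lambda_i,V_i,W_i$.

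For $g=A_\pi(\mathfrak p)^k$ put
$$a=\operatorname{tr}g,\qquad\omega=\det g,\qquad x=|a|^2,\qquad u=\Re(a^3\bar\omega).$$
By unitarity, the eigenvalues of $g$ are permuted by $z\mapsto1/\bar z$. Their moduli are therefore $R,1,R^{-1}$ with $1\le R\le|a|+2$. Also $\operatorname{tr}g^{-1}=\bar a$ and $\operatorname{tr}g^2=a^2-2\omega\bar a$. It follows that
$$\operatorname{tr}\mathrm{Ad}\,g=x-1,\qquad \operatorname{tr}\mathrm{Ad}\,g^2=x^2-4u+4x-1.$$
This gives the basic identities
$$W_\Pi=1-3x+2u,\qquad V_\Pi=x^2+x-2u=|a^2-\omega\bar a|^2.\tag{2}$$

**Lemma 6.** *Every $\Pi_i$ is unitary and controlled. Moreover $\mathbb E_\delta|V_i|$ and $\mathbb E_\delta|W_i|$ are finite for all $\delta>0$.*

*Proof.* Suppose some $\Pi_i$ has a nonunitary central character. Taking determinants shows that $R\ge N\mathfrak p^{\eta}$ for $k=1$ and all $\mathfrak p\notin S$, with a fixed $\eta>0$. Since $|a|\ge R-2$, this contradicts $\mathbb E_\delta x<\infty$ for small $\delta$.

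For any standard or Rankin–Selberg $L$-function of analytic conductor $C$, Hadamard factorization gives
$$\sum_\rho\Re\frac1{3-\rho}=\tfrac12\log C+O(1),$$
where the sum is over nontrivial zeros. Now
$$L^S(s,\pi\times\tilde\pi)=\zeta_K^S(s)\prod_iL^S(s,\Pi_i).\tag{3}$$
Hence the nontrivial zeros of $L(s,\Pi_i)$ occur, with multiplicity, among the nontrivial zeros of $L(s,\pi\times\tilde\pi)$ and the poles in $0<\Re s<1$ of its local factors at $S$. These poles contribute $O(\log N\mathfrak p)$ to the sum at a finite place and $O(1)$ at an infinite place. Thus $\log C(\Pi_i)\ll\mathcal L$.

Finally, $|V_i|+|W_i|\ll R^4\ll1+x^2$. The function $x^2=(1+\sum_i\lambda_i)^2$ has finite average by Rankin–Selberg theory. ∎

Call $\pi$ *good* if $\Pi$ is cuspidal or has exactly two constituents, of degrees $3$ and $5$. The next lemma is a coarse form of Gan's classification of the lifts [Ga]. We prove it using only the existence of $\Pi$.

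**Lemma 7.** *(a) If $\pi$ is good, each $\Pi_i$ is self-dual and $L^S(s,\Pi_i,\wedge^2)$ has no pole at $s=1$.*

*(b) If $\pi$ is not good, it becomes a sum of three characters after at most three small extensions.*

*Proof.* (a) The constituents have distinct degrees, so each is self-dual. In odd degree there is no pole. If $\Pi$ is cuspidal, then $\langle x\rangle=1$ and $\langle x^2\rangle=2$. By (2) and Minkowski's inequality, $\langle V_\Pi\rangle^{1/2}\ge\sqrt2-1>0$. The number $\langle V_\Pi\rangle$ is an order of pole, hence an integer. Therefore $\langle W_\Pi\rangle=1-\langle V_\Pi\rangle\le0$.

(b) There are three cases.

*Case 1: $\Pi$ contains a character $\chi$.* Since $\langle x\rangle=1$, we have $\chi\ne1$. Since $\langle x\bar\chi\rangle\ge1$, we have $\pi\cong\pi\otimes\chi$. So $\chi$ is cubic, and $\pi$ splits over the corresponding extension [AC].

*Case 2: $\Pi$ contains a cuspidal $\tau$ of degree 2.* Then $\langle x\bar\lambda_\tau\rangle\ge1$, so $\pi$ is a constituent of the isobaric product $\pi\boxtimes\tilde\tau$ of [KS]. For nondihedral $\tau$, this product has type $6$, $2+4$ or $2+2+2$ [RW2]. Hence $\tau$ is dihedral, and a small quadratic extension leads to Case 1.

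*Case 3: $\Pi$ has type $4+4$.* Let $\omega_i$ be the central character of $\Pi_i$, so that $\omega_1\omega_2=1$. By [K2], $\wedge^2\Pi_i$ is an isobaric sum of unitary cuspidal representations. Put
$$d_i=\det\big(1-A_{\Pi_i}(\mathfrak p)^k\big)=1-\lambda_i+W_i-\omega_i\bar\lambda_i+\omega_i .$$
Since $1$ is an eigenvalue of $\mathrm{Ad}\,g$, we have $d_1d_2=0$. If $\Pi_2\cong\tilde\Pi_1$, this forces $d_1=0$ identically, whereas $\langle d_1\rangle\ge1$. So both $\Pi_i$ are self-dual, and $\omega_1=\omega_2$ has order at most two.

Suppose $\omega_1=1$. Then $d_i=2-2\lambda_i+W_i$, and
$$0=\langle d_1d_2\rangle\ge4-2\langle\lambda_1W_2\rangle-2\langle\lambda_2W_1\rangle .$$
After relabelling, $\wedge^2\Pi_1=\Pi_2\boxplus\xi$, where $\xi$ has degree $2$ and trivial central character. For $\mathrm{SL}_4$, the representation $\wedge^2\wedge^2$ is the adjoint representation. Hence
$$\lambda_1^2-1=W_2+\lambda_2\lambda_\xi+1 .$$
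The left side has mean $0$ and the right side has mean at least $1$. This is a contradiction.

Thus type $4+4$ requires $\omega_1$ to have order exactly two. Over the corresponding quadratic extension the lift cannot have type $4+4$, so Case 1 or Case 2 applies there. ∎

## 4. The adjoint $L$-function

In §§4–5, $\varepsilon>0$ is a small constant, $\delta=\varepsilon/\mathcal L$, and $\mathbb E=\mathbb E_\delta$. Implied constants do not depend on $\varepsilon$.

**Proposition 8.** *If $\pi$ is good, no $L(s,\Pi_i)$ has a real zero in $[1-c/\mathcal L,1)$, for some $c\gg1$.*

*Proof.* Suppose $\beta$ is such a zero with $1-\beta\le\varepsilon\delta$. By (3) it is a zero of $L^S(s,\pi\times\tilde\pi)$. Lemma 5(a) gives the sparsity estimate
$$\mathbb Ex\le1-\frac1{1+\varepsilon}+O(\varepsilon)\ll\varepsilon .$$
Expanding $x^2=(1+\sum_i\lambda_i)^2$, the same lemma gives $\mathbb Ex^2\le3+O(\varepsilon)$. Therefore
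$$|\mathbb Eu|\le\mathbb Ex^{3/2}\le(\mathbb Ex)^{1/2}(\mathbb Ex^2)^{1/2}\ll\sqrt\varepsilon .$$
Lemmas 4 and 5(b) give $\mathbb E1=1+O(\varepsilon)$. By (2), we conclude that $\mathbb EW_\Pi=1+O(\sqrt\varepsilon)$.

On the other hand, $W_\Pi=\sum_iW_i+\sum_{i<l}\lambda_i\lambda_l$. By Lemma 7(a), none of the corresponding $L$-functions has a pole on $\Re s=1$. So Lemma 5(a) gives $\mathbb EW_\Pi\le O(\varepsilon)$. For small $\varepsilon$ this is a contradiction, and we may take $c=\varepsilon^2$. ∎

## 5. Proof of Theorem 1

### Reductions

There are no zeros with $\Re s\ge1$, by Shahidi's theorem. Suppose that $\beta+it$ is a zero with
$$0<1-\beta\le\varepsilon^2/\mathcal L=\varepsilon\delta,\qquad\mathcal L=\log\big(C(\pi)C(\pi')(|t|+3)\big).$$
We derive a contradiction when $\varepsilon$ is small in terms of $F$.

Replace $\pi$ by $\pi\otimes|\cdot|^{it}$ and $\pi'$ by its contragredient. Let $S$ consist of $S_F$, the places dividing $2D_F\infty$, and the ramified places of $\pi$ and $\pi'$. Then
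$$L^S(\beta,\pi\times\tilde\pi')=0 .$$
Both representations are controlled, and both have lifts by Proposition 3. Let $b,\omega',y,u'$ be the analogues for $\pi'$ of $a,\omega,x,u$.

Put $J=48$ and $\psi=\omega\bar\omega'$, a controlled character. If $\psi^*$ has order at most $16J$, pass to the small extension that makes it trivial. In either case we then have
$$|j|<J,\quad1\le n\le16,\quad(\psi^*)^{jn}=1\quad\Longrightarrow\quad(\psi^*)^j=1.\tag{4}$$

Suppose that one of $\pi,\pi'$ is now noncuspidal or not good. By Lemma 7(b), further small extensions make it a sum of characters. The Rankin–Selberg $L$-function is then a product of standard $L$-functions of degree $1$ or $3$. It still vanishes at $\beta$, contrary to Lemma 4. So both representations are good.

If $\pi'^*\cong\pi^*$, then $L^S(s,\pi\times\tilde\pi')$ is a shift of (3). Lemma 4 and Proposition 8 exclude the zero.

We may therefore assume that $L^S(s,\pi\times\tilde\pi')$ is entire. Lemma 5(a) gives the sparsity estimate
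$$\mathbb E|a+b|^2=\mathbb Ex+\mathbb Ey+2\Re\,\mathbb E(a\bar b)\le2-\frac2{1+\varepsilon}+O(\varepsilon)\ll\varepsilon.\tag{5}$$

### The square weight

Define
$$w=\frac1J\Big|\sum_{j=0}^{J-1}\psi^j\Big|^2=\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)\psi^j .$$
Then
$$0\le w\le J,\qquad|1-\psi|^2w=\frac{|1-\psi^J|^2}J\le\frac4J.\tag{6}$$
Put $P_j=\delta^2/(\delta^2+j^2t_\psi^2)$ if $(\psi^*)^j=1$, and $P_j=0$ otherwise. Set
$$m=\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)P_j\ge1,\qquad\mathbb E'f=\frac{\mathbb E(fw)}m .$$
For real $f$, the number $\mathbb E(fw)$ is a combination of the numbers $\Re\,\mathbb E(f\psi^j)$ with positive coefficients. We may therefore apply Lemma 5 term by term.

We claim that $L(s,\psi^j)$ and $L(s,\Pi_i\otimes\psi^j)$ have no zero in a disc $|s-1|\le c/\mathcal L$, where $c\gg1$. For $L(s,\psi^j)$ this is Lemma 4. For $L(s,\Pi_i\otimes\psi^j)$ with $(\psi^*)^j=1$, it follows from Lemma 4 and Proposition 8. If $(\psi^*)^j\ne1$, then (4) and a comparison of central characters show that $\Pi_i\otimes(\psi^*)^j$ is not self-dual, so Lemma 4 suffices. Lemma 5(b) now yields
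$$\mathbb E'1=1+O(\varepsilon),\qquad\mathbb E'\lambda_i=O(\varepsilon),\qquad\mathbb E'x=1+O(\varepsilon).\tag{7}$$

By (4), the functions $L^S(s,\Pi_i\times\Pi_l\otimes\psi^j)$ and $L^S(s,\Pi_i,\mathrm{Sym}^2\otimes\psi^j)$ can have a pole on $\Re s=1$ only if $(\psi^*)^j=1$. The first also requires $i=l$. Any such pole is at $1-ijt_\psi$. Hence Lemma 5(a) yields
$$\mathbb E'(\lambda_i\lambda_l)\le\mathbf 1_{i=l}+O(\varepsilon),\qquad\mathbb E'V_i\le1+O(\varepsilon),\qquad\mathbb E'x^2\le3+O(\varepsilon).\tag{8}$$
The same estimates hold for $\pi'$.

### The lower bound

If $\Pi$ is cuspidal, then $W_\Pi=\lambda_\Pi^2-V_\Pi\ge-V_\Pi$. So $\mathbb E'W_\Pi\ge-1-O(\varepsilon)$.

Otherwise let $\Pi_1$ and $\Pi_2$ have degrees $3$ and $5$. Then
$$W_\Pi=W_1+\lambda_1\lambda_2+\lambda_2^2-V_2\ge W_1-\tfrac14\lambda_1^2-V_2 .$$
Here $W_1$ is the trace function of the twist of $\tilde\Pi_1$ by the central character of $\Pi_1$. This twist is cuspidal on $\mathrm{GL}_3$, so Lemmas 4 and 5(b) give $\mathbb E'W_1=O(\varepsilon)$.

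In both cases (8) gives $\mathbb E'W_\Pi\ge-\frac54-O(\varepsilon)$. By (2) and (7),
$$2\,\mathbb E'u=\mathbb E'W_\Pi+3\,\mathbb E'x-\mathbb E'1\ge\tfrac34-O(\varepsilon).$$
The same holds for $u'$, and therefore
$$\mathbb E'(u+u')\ge\tfrac34-O(\varepsilon).\tag{9}$$

### The upper bound

Since $\bar\omega'=\bar\omega\psi$,
$$u+u'=\Re\big((a^3+b^3)\bar\omega'\big)+\Re\big(a^3\bar\omega(1-\psi)\big)\le\tfrac32|a+b|(x+y)+x^{3/2}|1-\psi| .$$
By (5) and (6), $\mathbb E'|a+b|^2\ll\varepsilon$. Cauchy–Schwarz and (8) then show that the first term on the right has average $O(\sqrt\varepsilon)$. For the second term, (6) and (8) give
$$\mathbb E'\big(x^{3/2}|1-\psi|\big)\le(\mathbb E'x^2)^{1/2}\Big(\frac4J\,\mathbb Ex\Big)^{1/2}\le\sqrt{12/J}+O(\varepsilon)=\tfrac12+O(\varepsilon).$$
Thus $\mathbb E'(u+u')\le\frac12+O(\sqrt\varepsilon)$. For small $\varepsilon$ this contradicts (9), which proves Theorem 1. ∎

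## 6. Proof of Corollary 2

Take $K=F$, with $S$ and $\mathcal L$ as at the start of §5. All local Rankin–Selberg parameters have modulus at most $N\mathfrak p^{4/5}$, by the bounds of Luo–Rudnick–Sarnak and Müller–Speh (see [TZ, §2]). Removing Euler factors therefore creates no zeros near $1$. By Theorem 1, Lemma 5(b) applies.

(1) Let $Z(s)=L^S(s,\pi\times\tilde\pi)$. The logarithmic derivative of $(s-1)Z(s)$ is $O(\mathcal L)$ on $(1,1+1/\mathcal L]$. Hence
$$\operatorname*{Res}_{s=1}Z(s)\asymp\mathcal L^{-1}Z(1+1/\mathcal L)\ge\mathcal L^{-1}.$$
The omitted Euler factors have nonnegative coefficients [HR], so they are at least $1$ at $s=1$. Dividing by the residue of $\zeta_F$ gives the claim.

(2) Let $Z(s)=L^S(s+it,\pi\times\pi')$ and $s_0=1+1/\mathcal L$. In the same way, $|Z(1)|\asymp|Z(s_0)|$. Also
$$\big|\log|Z(s_0)|\big|\le\sum_{\mathfrak p,k}\frac{x+y}{2kN\mathfrak p^{ks_0}} .$$
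For fixed $\pi,\pi'$ the right side is $\log\mathcal L+O_{\pi,\pi'}(1)$. This gives the first bound.

Uniformly in $\pi,\pi'$, Lemmas 5(a) and 6 give $\mathbb E_{1/\mathcal L}(x^2+y^2)\ll1$. Since $\sum_{\mathfrak p,k}(k^2N\mathfrak p^k\log N\mathfrak p)^{-1}\ll1$, Cauchy–Schwarz bounds the right side by $O(\mathcal L^{1/2})$. The omitted Euler factors contribute $\ll\sum_{\mathfrak p\in S}N\mathfrak p^{-1/5}\ll\mathcal L^{4/5}$ to the logarithm. ∎

## 7. Proof of Proposition 3

This section is independent of §§2–6.

### Quoted facts

Let $G=\mathrm{PGSO}_8$ be split, let $\theta$ be its pinned triality automorphism, and put $\tilde G=G\theta$. At real places we use only test functions on the split member of the $K$-space.

By [Ga, §3], the elliptic endoscopic groups of $\tilde G$ are the split groups
$$H_1=\mathrm G_2,\qquad H_2=\mathrm{SL}_3,\qquad H_3=\mathrm{SO}_4 ,$$
and these endoscopic data have no outer automorphisms. The composite $\hat H_2\to\mathrm{Spin}_8\to\mathrm{GL}_8$ is $\mathrm{Ad}$.

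Conjugacy classes of Levi subspaces $\tilde L$ of $\tilde G$ correspond to conjugacy classes of Levi subgroups $M$ of $H_1$, with $M$ elliptic endoscopic for $\tilde L$. Their relative Weyl groups agree, because $W(G)^\theta=W(H_1)$.

Write $f^H$ for endoscopic transfer. We use the following results of [MW].

**(T1)** (Chapter X.) There is a finite set $S_F$, containing the archimedean places, with the following property. Let $S\supset S_F$ be finite, let $\nu$ be an infinitesimal character, and let $c=(c_v)_{v\notin S}$ be a family of Satake parameters. Then, for test functions $f$ on $\tilde G(F_S)$,
$$I^{\tilde G}_{\mathrm{disc},\nu,c}(f)=\sum_{i=1}^3\iota_i\,S^{H_i}_{\mathrm{disc},\nu,c}(f^{H_i}),\qquad\iota_i>0 .$$
On the right one sums over all preimages of $(\nu,c)$. For an untwisted group $H$, the stable distribution $S^H_{\mathrm{disc},\nu,c}$ equals the trace on the $(\nu,c)$-part of the discrete spectrum, plus terms from proper Levi subgroups and from proper elliptic endoscopic groups unramified outside $S$.

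**(T2)** (§§I.3, VI.3.) Transfer commutes with constant terms. Transfer factors satisfy the product formula on rational matching pairs. Outside $S_F$ they are normalized so that the fundamental lemma holds.

**(T3)** (§§I.4.2, I.4.11–4.12.) At a finite place, transfer identifies the cuspidal orbital integrals on a twisted space with the direct sum of the automorphism-invariant cuspidal stable orbital integrals on its elliptic endoscopic groups. Moreover, every Weyl-invariant cuspidal orbital integral on a Levi subspace $\tilde L$ is the constant term of a function on $\tilde G$. This function can be chosen to have zero constant term on all other classes of Levi subspaces of no larger semisimple rank.

For $H_1$, $H_2$ and the Levi subgroups of $H_1$, the automorphisms in (T3) act trivially.

### Two lemmas on transfer

The maximal Levi subgroup $M\cong\mathrm{GL}_2$ of $H_2$ is also a Levi subgroup of $H_1$. In both roles it is the same endoscopic datum for one Levi subspace $\tilde L$ [Ga, §3.3]. Indeed, $H_1$ is defined by $\hat\theta$, and $H_2$ is defined by $s\hat\theta$ with $s$ in the identity component of $Z(\hat L)^{\hat\theta}$.

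**Lemma 9.** *There are constants $\kappa_v\ne0$, with $\prod_{v\in S}\kappa_v=1$, such that for every irreducible representation $r$ of $M(F_v)$ and every $f_v$,*
$$\operatorname{tr}\big(\mathrm{Ind}_M^{H_2}r\big)(f_v^{H_2})=\kappa_v\operatorname{tr}\big(\mathrm{Ind}_M^{H_1}r\big)(f_v^{H_1}).$$

*Proof.* The transfer factors for $H_1$ and $H_2$ restrict to transfer factors for the same datum $(M,\tilde L)$. Their ratio there is thus a constant $\kappa_v$. Compatibility with constant terms gives the identity. The fundamental lemma gives $\kappa_v=1$ for $v\notin S$. Applying the product formula to a rational matching pair in the split tori gives $\prod_v\kappa_v=1$. ∎

Let $U$ be a finite set of places containing the archimedean ones. A *positive sum* on $H_1(F_U)$ is a nonempty sum of characters of finite-length unitary representations, with positive coefficients. We require that only finitely many terms have vectors fixed by any given compact open subgroup at the finite places.

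**Lemma 10.** *If $\Theta$ is a stable positive sum, then $\Theta(f^{H_1})\ne0$ for some $f$.*

*Proof.* We first show that transfer to $H_1$ is surjective at a finite place. Let $h$ be a stable orbital integral, and let $M'$ be a Levi subgroup of least semisimple rank with nonzero constant term $h_{M'}$. Then $h_{M'}$ is cuspidal and Weyl-invariant. By (T3) it is the transfer of a cuspidal element on the corresponding Levi subspace. Average this element over the common relative Weyl group, extend it to $\tilde G$ by (T3), and subtract the resulting transfer from $h$. After finitely many such steps nothing remains.

We can therefore choose the finite components of $f$ to transfer to the characteristic function of a small compact open subgroup. What remains of $\Theta$ is a nonzero finite positive combination $\Theta_\infty$ of unitary characters of $H_1(F_\infty)$. It is a stable, locally integrable function, analytic on the regular set. It is positive on $h*h^*$ when $h$ is close to a Dirac mass at $1$. Hence $\Theta_\infty(\gamma)\ne0$ for some strongly $G$-regular $\gamma$ in the identity component of its maximal torus.

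This torus has an admissible embedding into the split group [KoS, Lemma 3.3.B]. The norm map of tori is onto on identity components. So $\gamma$ is a norm of some $\tilde\gamma\in\tilde G(F_\infty)$.

Take $f_\infty\ge0$ concentrated near $\tilde\gamma$. Because $W(H_1)=W(G)^\theta$, its transfer is concentrated near the single stable class of $\gamma$, where it has nearly constant argument. Weyl's integration formula gives $\Theta_\infty(f_\infty^{H_1})\ne0$. By continuity, $f_\infty$ may then be replaced by a function finite under a maximal compact subgroup. ∎

### The comparison

Enlarge $S_F$ so that it contains the places dividing $2D_F$ and so that
$$G(\mathbb A)=G(F)\,G(F_{S_F})\prod_{v\notin S_F}G(\mathcal O_v).$$
Let $S$ consist of $S_F$ and the ramified places of $\pi$. Let $(\nu,c)$ be the image in $\hat G$ of the data of $\pi$.

Suppose that the required $\Pi$ does not exist. Then $c$ cannot come from an automorphic representation, unramified outside $S$, of any of the following groups. In each case the eight-dimensional parameter would have an automorphic transfer, compatible at every $v\notin S$.

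- **The group $G$.** Pull back to $\mathrm{SO}_8$ and apply [Ar] to the cuspidal support. For compatibility at all unramified places see [Tai, Lemma 4.1.1].
- **The group $\mathrm{SO}_4$.** The parameter has type $1+3+4$, and [GJ, Ra] apply.
- **The endoscopic group $\mathrm{PGL}_3$ of $\mathrm G_2$.** The parameter has type $1+1+3+\bar3$.
- **Proper Levi subgroups of $H_1$ and $H_2$.** The parameter is a sum of characters and twists of the standard and symmetric square representations of $\mathrm{GL}_2$, and [GJ] applies.
- **Endoscopic tori split by a cyclic extension of degree 2 or 3.** Automorphic induction [AC] applies.

The proper elliptic endoscopic groups of $\mathrm G_2$ are $\mathrm{SO}_4$ and $\mathrm{PGL}_3$. Those of $\mathrm{SO}_4$ and $\mathrm{SL}_3$ are tori as above, and $\mathrm{PGL}_3$ has none. Hence (T1) reduces to
$$\iota_1\Theta_1(f^{H_1})+\iota_2\Theta_2(f^{H_2})=0\qquad\text{for all }f.\tag{10}$$
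Here $\Theta_i$ is the character of the $(\nu,c)$-part of the discrete spectrum of $H_i$, and it is stable.

We have $\Theta_2\ne0$. To see this, restrict to $\mathrm{SL}_3$ a form in $\pi$ that is unramified outside $S$ and whose Whittaker function is nonzero at $1$.

All constituents of $\Theta_2$ are cuspidal, since $c$ does not come from a proper Levi subgroup. They therefore occur in restrictions of cuspidal representations of $\mathrm{GL}_3$ [HS]. Stability makes the multiplicities constant on $\mathrm{GL}_3(F_S)$-orbits. Thus
$$\Theta_2=\sum_\tau m_\tau\prod_{v\in S}\operatorname{tr}\tau_v,\qquad m_\tau>0,$$
where each $\tau_v$ is the restriction of an irreducible generic unitary representation of $\mathrm{GL}_3(F_v)$. By the classification of the generic unitary dual, there are two possibilities. Either $v$ is finite and $\tau_v$ is square-integrable, or $\tau_v=\mathrm{Ind}_M^{H_2}r_v$ with $r_v$ unitary.

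Choose $\tau^0$ whose set $D$ of square-integrable places is maximal. For $v\in D$, use (T3) to choose $f_v$ such that $f_v^{H_1}=0$ and $f_v^{H_2}$ is a pseudo-coefficient of a constituent of $\tau_v^0$. Only those $\tau$ that agree with $\tau^0$ on $D$ survive in (10). By maximality, they are induced at every place of $U=S\setminus D$.

By Lemma 9, their total contribution is $\iota_2\big(\prod_{v\in U}\kappa_v\big)\Theta'(f_U^{H_1})$, where
$$\Theta'=\sum_{\tau\text{ surviving}}m_\tau\prod_{v\in U}\operatorname{tr}\mathrm{Ind}_M^{H_1}r_v .$$
This is stable, being induced from $\mathrm{GL}_2$. It is a positive sum, because bounding the level of $\mathrm{Ind}_M^{H_1}r_v$ bounds the level of $r_v$, and hence that of $\tau_v$.

If $D\ne\emptyset$, then (10) says that $\Theta'$ vanishes on all transfers. If $D=\emptyset$, then $\prod_{v\in U}\kappa_v=1$, and (10) says that $\iota_1\Theta_1+\iota_2\Theta'$ vanishes on all transfers. Both conclusions contradict Lemma 10. ∎

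## References

- [AC] J. Arthur, L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Studies 120 (1989).
- [AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.
- [Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).
- [Ba1] W. Banks, *Twisted symmetric-square L-functions and the nonexistence of Siegel zeros on GL(3)*, Duke Math. J. 87 (1997).
- [Ba2] W. Banks, *On the OpenAI proof that Landau–Siegel zeros do not exist*, arXiv:2610.15483.
- [Be] D. Belt, *On the holomorphy of exterior-square L-functions*, arXiv:1108.2200.
- [BGTZ] K. Benli, S. Goel, H. Twiss, A. Zaman, *Explicit Deuring–Heilbronn phenomenon for Dirichlet L-functions*, arXiv, October 2024.
- [Br] F. Brumley, *Effective multiplicity one on GL(N) and narrow zero-free regions for Rankin–Selberg L-functions*, Amer. J. Math. 128 (2006).
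- [Ga] W. T. Gan, *Triality and adjoint lifting for GL(3)*, arXiv:2512.08307.
- [GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. ÉNS 11 (1978).
- [GL] S. Gelbart, E. Lapid, *Lower bounds for L-functions at the edge of the critical strip*, Amer. J. Math. 128 (2006).
- [HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.
- [He] G. Henniart, *Correspondance de Langlands et fonctions L des carrés extérieur et symétrique*, IMRN (2010).
- [HL] J. Hoffstein, P. Lockhart, *Coefficients of Maass forms and the Siegel zero*, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994).
- [HR] J. Hoffstein, D. Ramakrishnan, *Siegel zeros and cusp forms*, IMRN (1995).
- [HS] K. Hiraga, H. Saito, *On L-packets for inner forms of SL(n)*, Mem. AMS 215 (2012).
- [HT] G. Harcos, J. Thorner, *Tatuzawa's theorem for Rankin–Selberg L-functions*, arXiv:2508.10844.
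- [HuT] P. Humphries, J. Thorner, *Towards a GL(n) variant of the Hoheisel phenomenon*, arXiv:2004.09488.
- [K1] H. Kim, *Langlands–Shahidi method and poles of automorphic L-functions: application to exterior square L-functions*, Canad. J. Math. 51 (1999).
- [K2] H. Kim, *Functoriality for the exterior square of GL(4) and the symmetric fourth of GL(2)*, J. Amer. Math. Soc. 16 (2003).
- [KoS] R. Kottwitz, D. Shelstad, *Foundations of twisted endoscopy*, Astérisque 255 (1999).
- [KS] H. Kim, F. Shahidi, *Functorial products for GL(2)×GL(3) and the symmetric cube for GL(2)*, Ann. of Math. 155 (2002).
- [MW] C. Mœglin, J.-L. Waldspurger, *Stabilisation de la formule des traces tordue*, Progr. Math. 316–317 (2016).
- [OA] OpenAI, *Uniform exclusion of Landau–Siegel zeros*, preprint, October 1, 2026.
- [Ra] D. Ramakrishnan, *Modularity of the Rankin–Selberg L-series, and multiplicity one for SL(2)*, Ann. of Math. 152 (2000).
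- [RW1] D. Ramakrishnan, S. Wang, *On the exceptional zeros of Rankin–Selberg L-functions*, Compositio Math. 135 (2003).
- [RW2] D. Ramakrishnan, S. Wang, *A cuspidality criterion for the functorial product on GL(2)×GL(3), with a cohomological application*, IMRN (2004).
- [Sh] F. Shahidi, *A proof of Langlands' conjecture on Plancherel measures; complementary series for p-adic groups*, Ann. of Math. 132 (1990).
- [St] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).
- [Tai] O. Taïbi, *Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula*, Ann. Sci. ÉNS 50 (2017).
- [Tak] S. Takeda, *On a certain metaplectic Eisenstein series and the twisted symmetric square L-function*, arXiv:1506.04791.
- [Th] J. Thorner, *Power sums and Siegel-type zero-free regions for L-functions*, arXiv:2608.12257.
- [TZ] J. Thorner, S. Zhao, *Landau–Siegel zeros of Rankin–Selberg L-functions*, arXiv:2601.04189.
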